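\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}

\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Critical points]{Lower bounds for critical points of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $M$ be a closed connected surface with a smooth Riemannian metric. By an eigenfunction we mean a nonconstant real solution of
\begin{equation}
\Delta u=-\lambda\,u\,.
\end{equation}
We write $N(u)$ for the number of its critical points, which may be infinite.

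An eigenfunction oscillates on the scale $\lambda^{-1/2}$, and Yau asked whether $N(u)$ has to grow with $\lambda$; see problem $76$ in \cite{Y1} and \cite{Y2}. We show that it does, at the optimal rate, on all surfaces outside of one explicit family:

\begin{Thm}\label{t:main}
Suppose that $M$ is not a torus with a nonzero Killing field. Then there is a constant $c=c(M)>0$ such that every eigenfunction satisfies
\begin{equation}
N(u)\geq c\,\sqrt{\lambda}\,.
\end{equation}
\end{Thm}

Thus Yau's question has a positive answer for every metric on every closed surface other than the torus, and for a generic metric on the torus. The exponent cannot be raised: on the round sphere, $\operatorname{Re}\,(x_1+ix_2)^l$ has eigenvalue $l(l+1)$ and, for $l\geq2$, exactly $2l+2$ critical points.

\vskip2mm
The exception in the theorem is needed. In \cite{JN}, Jakobson and Nadirashvili found a metric of revolution on the torus with a sequence of eigenfunctions for which $N(u)$ is bounded. This left the question open for other metrics, even generic ones. At the other extreme, Buhovsky, Logunov and Sodin, \cite{BLS}, found a torus whose eigenfunctions can have infinitely many isolated critical points.

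Every nodal domain contains a critical point. Hence $N(u)$ grows along the sequences with many nodal domains that were found on surfaces with a reflection by Ghosh, Reznikov and Sarnak, \cite{GRS}, and by Jung and Zelditch, \cite{JZ}. This route cannot cover all eigenfunctions, since spherical harmonics of high degree can have just two nodal domains, \cite{L}. We know of no earlier proof that $N(u)\to\infty$ for all eigenfunctions of a generic metric, or of a negatively curved one.

\vskip2mm
Our starting point is the argument of Colding and Minicozzi for nodal sets, \cite{CM}. They cover $M$ by balls of radius about $\lambda^{-1/2}$ and call a ball good if $u$ has bounded doubling on it. Summing the failed doubling inequality shows that the other balls carry little of the $L^2$ norm, so a local estimate is needed only on the good ones. We run this argument for the distance from $u$ to the plane waves instead of for $u$. It shows that an eigenfunction with few critical points is very close to a plane wave on most balls. The amplitudes and directions of these waves then converge and define a Killing field. A separate argument rules out spheres and Klein bottles of revolution.

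Several other ideas are borrowed. The function $|\nabla u|^2+\lambda u^2$ is a classical $P$-function, \cite{Sp}, and a close relative appears in Dong's work on nodal sets, \cite{D}. The angle of $\nabla u$ was used for rigidity of planar Euler flows by Hamel and Nadirashvili, \cite{HN}. The test fields in Lemma \ref{l:law} are modelled on the entropies for the eikonal equation in \cite{DKMO} and \cite{JOP}. Lemma \ref{l:low} combines De Giorgi's iteration with a determinant estimate of the kind studied by Serre, \cite{Se}.

\vskip1mm
We do not decide which tori with a Killing field violate the bound, and the proof does not give an explicit $c$.

\section{Finding balls where $u$ is nearly a plane wave}

Passing to a double cover if necessary, we work on an oriented surface. Let $J$ be rotation by $\pi/2$ and $K$ the curvature. We write $|E|$ for the area of a set $E$, and put
\begin{equation}
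k=\sqrt\lambda\,,\qquad P=|\nabla u|^2+k^2u^2\,,\qquad w(s)=\min\{s,1/s\}\,.
\end{equation}
Note that $w(st)\geq w(s)w(t)$. Away from the critical points, let $n=\nabla u/|\nabla u|$ and let $\omega=\ip{\nabla n}{Jn}$ be the $1$-form that measures the turning of $n$. In the frame $n,Jn$ we have $k^2u=-u_{11}-u_{22}$, so
\begin{equation}\label{e:frame}
\nabla P=2|\nabla u|\,(-u_{22},u_{12})\,,\qquad
\omega=\frac{(u_{12},u_{22})}{|\nabla u|}=-\frac{J\nabla P}{2|\nabla u|^2}\,.
\end{equation}
Define
\begin{equation}\label{e:Phi}
\Phi=\frac{|\nabla P|^2}{P\,|\nabla u|^2}=\frac{4\,|\nabla^2u(Jn)|^2}{P}\geq|\nabla\log P|^2\,,
\end{equation}
with $\Phi=0$ on the critical set. Let $\mu$ be the measure with density $w(P)\Phi$. The first lemma bounds $\mu$ in terms of $N(u)$, however $u$ is normalized.

\begin{Lem}\label{l:flux}
We have $\mu(M)\leq8\pi N(u)+4\int_M|K|$.
\end{Lem}

\begin{proof}
Assume that $N(u)<\infty$, and let $s>0$ be a regular value of $P$. There are no critical points of $u$ on $\{P=s\}$. At a critical point in $\{P>s\}$ we have $u\neq0$, so the Hessian is not zero. The field $\nabla u$ is then locally equivalent to a map $(x,y)\mapsto(x,h(x,y))$, and its index is at most one. Since $d\omega$ is $-K$ times the area form, \eqref{e:frame} and Stokes' theorem give
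\begin{equation}
\int_{\{P=s\}}\frac{|\nabla P|}{2|\nabla u|^2}=\int_{\partial\{P>s\}}\omega\leq2\pi N(u)+\int_M|K|\,.
\end{equation}
Multiply by $2w(s)/s$, integrate in $s$, and use the coarea formula.
\end{proof}

The rest of this section is local. Let $D_t$ be the coordinate disc $\{|z|<t\}$ and $D=D_1$. Suppose that $g_j=\rho_j^2|dz|^2$ converges smoothly on $\overline D$ to a metric $\rho^2|dz|^2$. We call nonzero solutions of $\Delta_{g_j}u_j=-k_j^2u_j$ on $D$ a \emph{low energy sequence} if
\begin{equation}
k_j\to\infty\qquad\text{and}\qquad\mu_j(D)=o(k_j)\,.
\end{equation}
By Lemma \ref{l:flux}, eigenfunctions with $N(u_j)=o(k_j)$ form such a sequence in every isothermal chart. We fix a low energy sequence, take $j$ large, and usually drop the index. Constants do not depend on $j$, and the geodesic balls $B_t(x)$ will be centered in $D_{9/10}$.

We will use the tensor
\begin{equation}\label{e:T}
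T=du\otimes du-\tfrac12\,(|\nabla u|^2-k^2u^2)\,g\,,
\end{equation}
which satisfies $\dv T=0$, $\tr T=k^2u^2$ and $|T|\leq CP$.

\begin{Lem}\label{l:rellich}
If $t$ is below a fixed constant and $P\leq s$ on $\partial B_t(x)$, then $\int_{B_t(x)}P\leq Ct^2s$.
\end{Lem}

\begin{proof}
Pair $T$ with the gradient of $\frac12\dist(x,\cdot)^2$, whose derivative is $g+O(t^2)$. This gives $\int k^2u^2\leq Ct^2s+Ct^2\int P$. Let $a$ be a value of $u$ on $\partial B_t(x)$. Then $k^2a^2\leq s$, and $|u-a|\leq Ct\sqrt s$ on this circle, so
\begin{equation}
\int|\nabla u|^2=\int k^2u(u-a)+\int_{\partial B_t}(u-a)\,\partial_\nu u\leq2\int k^2u^2+Ct^2s\,.
\end{equation}
The lemma follows by combining the two bounds.
\end{proof}

A \emph{plane wave} is a function $a\sin(\ip{\xi}{y}+b)$ on the Euclidean plane with $|\xi|=1$. When $P(x)>0$, set
\begin{equation}
U_x(y)=\frac{k\,u(\exp_x(y/k))}{\sqrt{P(x)}}\,,\qquad
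\eta_R(x)=\inf_W\,\sup_{|y|\leq R}|U_x-W|\,,
\end{equation}
where $W$ runs over the plane waves. On bounded sets, the rescaled metric is Euclidean up to $O(k^{-2})$ in every $C^m$ norm. In this metric $\Delta U_x=-U_x$, and $Q=|\nabla U_x|^2+U_x^2$ equals $P/P(x)$.

The next lemma detects plane waves, but without a rate.

\begin{Lem}\label{l:flat}
Given $R,\epsilon>0$, there is $\delta>0$ with the following property for $k$ large. If $P(x)>0$ and $\mu(B_{3R/k}(x))\leq\delta\,w(P(x))$, then $\eta_R(x)\leq\epsilon$.
\end{Lem}

\begin{proof}
Suppose that this fails along a sequence with $\delta\to0$, and work in the rescaled metric with $U=U_x$. Let $F(s)=\int_1^s\sqrt{w(\tau)}\,d\tau/\tau$. By \eqref{e:Phi}, $\int_{B_{3R}}|\nabla F(Q)|^2\to0$.

Let $t\leq R$ be maximal with $Q\leq2$ on $B_t$. The function $(F(Q)-F(2))_+$ vanishes on $B_t$. By the Poincar\'e inequality, its scale-invariant $H^1$ norm on $B_{3t}$ tends to zero. The same is then true on some circle of radius between $2t$ and $3t$, so $Q\leq3$ on that circle. By Lemma \ref{l:rellich}, the average of $Q$ over $B_{2t}$ is bounded.

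Interior estimates, applied to $U(ty)$ and then to $(U(ty)-U(0))/t$, now bound $Q(ty)$ in $C^2(B_{3/2})$. Since $Q(0)=1$ and the energy of $F(Q)$ tends to zero, $Q(ty)\to1$ uniformly on $B_{3/2}$. Hence $t=R$ eventually, and a subsequence of $U$ converges to a Euclidean solution on $B_{3R/2}$ with $Q\equiv1$.

By \eqref{e:frame}, the direction of the gradient of this limit is locally constant. So the limit is a plane wave on an open set, and everywhere by analyticity. This is a contradiction.
\end{proof}

To get a rate we need a doubling condition. Given $d>1$, we say that $x$ is \emph{$d$-good} if
\begin{equation}
\eta_4(x)\leq2^d\,\eta_1(x)\,.
\end{equation}

\begin{Lem}\label{l:local}
Given $d$, there are $\epsilon_d>0$ and $C_d$ such that, if $x$ is $d$-good and $\eta_4(x)\leq\epsilon_d$, then
\begin{equation}
\eta_1(x)^2\leq C_d\int_{B_{2/k}(x)}\Phi+C_d\,k^{-4}\,.
\end{equation}
\end{Lem}

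\begin{proof}
Otherwise there is a sequence of $d$-good points with $\eta_4\to0$ and $\int\Phi+k^{-4}=o(\eta_4^2)$. Write $U_x=W+\eta_4V$, where $W$ is a plane wave and $|V|\leq1$ on $B_4$. After a rotation, $W=a\sin t$ with $t=y_1+b$ and $a\to1$. Along a subsequence, $b$ converges and $V$ converges in $C^2_{\rm loc}(B_4)$ to a Euclidean solution $V_\infty$. Moreover,
\begin{equation}
\frac{Q-a^2}{2\eta_4}\longrightarrow\cos t\;\partial_tV_\infty+\sin t\;V_\infty\qquad\text{in }C^1(B_2)\,.
\end{equation}
The right side is a constant $c_1$, because $\int_{B_2}|\nabla Q|^2=o(\eta_4^2)$. On a small square where $\cos t\neq0$, this gives $V_\infty=c_1\sin t+\psi(y_2)\cos t$, and the equation for $V_\infty$ gives $\psi''=0$. By analyticity,
\[
V_\infty=c_1\sin t+(c_2+c_3y_2)\cos t\qquad\text{on }B_4\,.
\]
This is the variation of a plane wave under a change of amplitude, phase and direction. Therefore $\eta_1=o(\eta_4)$, which is impossible at $d$-good points.
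\end{proof}

Fix a small $\epsilon>0$, to be chosen in the next proof. Call $x$ \emph{flat} if $P(x)>0$ and $\eta_6(x)\leq\epsilon$. Let $\chi$ be the minimum of $1$ and $k$ times the distance to the points that are not flat. Put
\begin{equation}
\eta=\eta_4+k^{-2}\ \text{ where }\chi=1\,,\qquad\eta=1\ \text{ where }\chi<1\,.
\end{equation}
The following lemma is our version of the summation in \cite{CM}.

\begin{Lem}\label{l:sum}
If $\epsilon$ is small enough, then
\begin{equation}
\int_{D_{3/4}}w(P)\,\eta^2\leq Ck^{-2}\,(\mu(D)+1)=o(1/k)\,.
\end{equation}
\end{Lem}

\begin{proof}
If $\chi(x)<1$ and $P(x)>0$, then $\eta_8(x)\geq c\,\epsilon$, since otherwise every point within $1/k$ of $x$ would be flat. Thus Lemma \ref{l:flat} gives
\begin{equation}\label{e:nonflat}
w(P(x))\leq C_\epsilon\,\mu(B_{24/k}(x))\qquad\text{whenever }\chi(x)<1\,.
\end{equation}

Let $\{x_i\}$ be a maximal $\frac1{2k}$-separated subset of $D_{9/10}$. It has $O(k^2)$ points, and the balls $B_{24/k}(x_i)$ have bounded overlap. Let $\zeta$ be a cutoff that is one on $D_{3/4}$ and is supported in $D_{4/5}$. Set
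\[
b_i=\zeta(x_i)^2\,w(P(x_i))\,\min\{\eta_1(x_i),1\}^2\,,
\]
with $b_i=0$ if $P(x_i)=0$. We claim that every flat $x$ satisfies
\begin{equation}\label{e:patch}
\zeta(x)^2\,w(P(x))\,\eta_4(x)^2\leq C_0\sum_{x_i\in B_{5/k}(x)}b_i+C_0\,k^{-2}\,,
\end{equation}
where $C_0$ does not depend on the small number $\epsilon$.

To see this, consider the $x_i$ for which $B_{1/(2k)}(x_i)$ meets $B_{4/k}(x)$. Since $x$ is flat, $\frac12\leq P(x_i)/P(x)\leq2$ and $\eta_1(x_i)\leq1$. The rescaled normal coordinates at $x$ and $x_i$ differ by a Euclidean motion up to $O(k^{-2})$. Hence $U_x$ is within $C\eta_1(x_i)+Ck^{-2}$ of a plane wave $W_i$ on the rescaled ball $B_{1/k}(x_i)$.

Along any line, the difference of two plane waves solves a monic fourth order ODE with bounded constant coefficients. So its supremum on $B_6$ is at most a fixed multiple of its supremum on any ball of radius $\frac13$ in $B_6$. Comparing the $W_i$ along chains of overlapping balls gives $\eta_4(x)\leq C\sum\eta_1(x_i)+Ck^{-2}$. Since $\zeta(x)^2\leq2\zeta(x_i)^2+Ck^{-2}$, we get \eqref{e:patch}.

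Now sort the $x_i$ into three groups. If $x_i$ is flat and not $d$-good, then $b_i$ is at most $4^{-d}$ times the left side of \eqref{e:patch} at $x_i$. The sum over this group is therefore at most $4^{-d}C_1(\sum_ib_i+1)$. Fix $d$ with $4^{-d}C_1\leq\frac12$, and then fix $\epsilon\leq\epsilon_d$. If $x_i$ is flat and $d$-good, Lemma \ref{l:local} gives $b_i\leq C\mu(B_{2/k}(x_i))+Ck^{-4}$. If $x_i$ is not flat, we use \eqref{e:nonflat}. Altogether,
\begin{equation}
\sum_ib_i\leq\frac12\sum_ib_i+C\,(\mu(D)+1)\,.
\end{equation}
To finish, integrate \eqref{e:patch} over $\{\chi=1\}$ and \eqref{e:nonflat} over $\{\chi<1\}$.
\end{proof}

It remains to name the direction and phase of the waves. Let $\xi$ be a measurable unit eigenvector for the largest eigenvalue of $du\otimes du-u\nabla^2u$. For an exact plane wave this tensor is $P\,\xi\otimes\xi$. At a flat point, interior estimates show that $U_x$ is within $C(\eta_4+k^{-2})$ of a plane wave in $C^3(B_3)$. So, on $\{\chi>0\}$, the field $\xi$ is smooth up to sign, and the phase
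\[
S=\arg\,(\ip{\nabla u}{\xi}+iku)
\]
is locally defined. Changing the sign of $\xi$ replaces $S$ by $\pi-S$. Comparison with the plane wave gives, on $\{\chi>0\}$,
\begin{equation}\label{e:wave}
|\nabla\xi|+|\nabla\log P|+|\nabla S-k\xi|\leq Ck\eta\,,\qquad|\ip{\nabla u}{J\xi}|\leq C\sqrt P\,\eta\,.
\end{equation}

\section{Limits of eigenfunctions with few critical points}

View the tangent bundle as a holomorphic line bundle and define a section of its square by
\begin{equation}
Z_j=P^{-2}\,\xi\otimes\xi\,.
\end{equation}
This does not depend on the sign of $\xi$. If $\theta$ is the angle of $\xi$ in an isothermal chart, then $Z_j$ is represented by the function $(\rho_jP)^{-2}e^{2i\theta}$.

The theorem rests on two propositions. The first produces a Killing field.

\begin{Pro}\label{p:compact}
There is $\delta_0>0$, depending only on $\rho$, with the following property. If a low energy sequence has $|\{P_j<1\}|\leq\delta_0$, then a subsequence of $Z_j$ converges in measure on $D_{1/2}$ to a holomorphic section $Z$ with $|Z|\leq4$. Where $Z\neq0$, the local square roots of $-Z$ are Killing fields.
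\end{Pro}

The second deals with surfaces of revolution.

\begin{Pro}\label{p:rev}
Suppose that a closed oriented surface contains an annulus with metric $dr^2+f(r)^2d\phi^2$. There is no sequence of eigenfunctions with $N(u_j)=o(k_j)$ such that, on this annulus,
\begin{enumerate}
\item $P_j$ tends to a positive multiple of $1/f$, and $\xi_j$ tends to $\partial_r$ up to sign, in measure;
\item the integral of $T(\partial_\phi,\partial_r)$ over each circle $\{r=\mathrm{const}\}$ is zero.
\end{enumerate}
\end{Pro}

We first deduce the theorem from these.

\begin{proof}[Proof of Theorem \ref{t:main}]
If the theorem fails, there are eigenfunctions with $N(u_j)=o(k_j)$. Since $N(u_j)\geq2$, we have $k_j\to\infty$. Let $\tilde M$ be $M$ if it is orientable, and the orientable double cover otherwise. Lift $u_j$ to $\tilde M$.

Cover $\tilde M$ by the half discs of finitely many isothermal charts. For a small fixed $\delta>0$, multiply $u_j$ by a constant so that
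\begin{equation}
|\{P_j<1\}|\leq\delta\leq|\{P_j\leq1\}|\,.
\end{equation}
By Lemma \ref{l:flux} and Proposition \ref{p:compact}, a subsequence of $Z_j$ converges in measure to a holomorphic section $Z$ on $\tilde M$. We have $|Z|\geq1$ on a set of area at least $\delta$, so $Z\not\equiv0$. The degree of the bundle is twice the Euler characteristic, so $\tilde M$ is a sphere or a torus.

Let $Y$ be a local square root of $-Z$. Near a zero of $Z$ of order $l$, the quantity $|Y|+|\nabla Y|$ is comparable to $|z|^{l/2-1}$. On the other hand, a Killing field satisfies $|\nabla^2Y|\leq C|Y|$, so this quantity is bounded above and below along rays. Hence $l=2$. It follows that on the sphere $Y$ is a global Killing field. The same holds on the torus, where $Z$ is constant in a flat coordinate. In both cases $P_j\to1/|Y|$ in measure, and $\xi_j$ becomes perpendicular to $Y$.

If $\tilde M$ is a sphere, then $Y$ has a zero and is a multiple of $\partial_\phi$ in polar coordinates there. The field $T(Y,\cdot)$ is divergence free, so its flux through each small geodesic circle about the zero vanishes. This contradicts Proposition \ref{p:rev}.

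If $\tilde M$ is a torus, then $M$ is a Klein bottle, by the hypothesis of the theorem. The deck transformation $\tau$ preserves $u_j$, so $\tau_*Y=\pm Y$. In a flat coordinate, $Y$ is constant and the linear part of $\tau$ is a reflection that preserves the lattice. Both eigenlines of this reflection contain lattice vectors, so the orbits of $Y$ are closed. Near an orbit the metric therefore has the form in Proposition \ref{p:rev}. The integral of $T(Y,JY)/|Y|$ is the same over all orbits, by the divergence theorem. It changes sign under $\tau$, which reverses orientation. So it vanishes, and we again contradict Proposition \ref{p:rev}.
\end{proof}

\subsection{Proof of the compactness}

We begin with a family of approximate conservation laws. Let $A$ be smooth on $[0,\infty)$, with $A''$ compactly supported in $(0,\infty)$. Put
\begin{equation}
v=J\nabla u\,,\qquad\Sigma_A=A(P)\,g-2A'(P)\,v\otimes v\,.
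\end{equation}

\begin{Lem}\label{l:sigma}
Let $X$ be a compactly supported Lipschitz vector field, and let $E=\{A''(P)\neq0\}$. Then
\begin{equation}\label{e:sigma}
\Big|\int\ip{\Sigma_A}{\nabla X}\Big|\leq\frac{C_A}k\,\Big(\mu(D)\,\sup|X|+\mu(D)^{\frac12}\,\|\nabla X\|_{L^2(E)}\Big)\,.
\end{equation}
The same holds on a closed surface in place of $D$.
\end{Lem}

\begin{proof}
We have $\dv v=0$, and $\nabla_vv=\frac12\nabla P$ by \eqref{e:frame}. Therefore $\dv\Sigma_A=-2A''(P)\ip v{\nabla P}\,v$. On a regular level curve $\{P=s\}$, let a dot denote the derivative along the unit tangent $-J\nabla P/|\nabla P|$. There we have
\[
\ip v{\nabla P}=|\nabla P|\,\dot u\qquad\text{and}\qquad v=\sqrt{s-k^2u^2}\;Jn\,.
\]
Set $H=\int_0^u\sqrt{s-k^2t^2}\,dt$, so that $|H|\leq s/k$. The coarea formula gives
\begin{equation}
\int\ip{\Sigma_A}{\nabla X}=2\int_0^\infty A''(s)\int_{\{P=s\}}\ip{Jn}X\,\dot H\;ds\,.
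\end{equation}
Integrating by parts along the level curve bounds the inner integral by $\frac sk\int(|\omega||X|+|\nabla X|)$. Now use the coarea formula again, together with $|\omega||\nabla P|=\frac12P\Phi$ and $|\nabla P|\leq P\Phi^{1/2}$. The claim follows from the Cauchy--Schwarz inequality, since $w(P)$ is bounded below on $E$.
\end{proof}

Both sides of \eqref{e:sigma} involve $\nabla X$ only where $P$ lies in the support of $A$. By inserting a cutoff, we may thus let a bounded $X$ jump across a closed set on which $P$ is outside this support.

The first use of \eqref{e:sigma} is a lower bound for $P$.

\begin{Lem}\label{l:low}
If $\delta_0$ is small and $|\{P_j<1\}|\leq\delta_0$, then $|D_{3/4}\cap\{P_j\leq\frac12\}|\to0$.
\end{Lem}

\begin{proof}
Set $s_l=\frac12+2^{-l-1}$ and $t_l=\frac34+2^{-l-3}$, and let
\[
m_l=\limsup_j|D_{t_l}\cap\{P_j<s_l\}|\,.
\]
Choose a nonincreasing $A$ that is one on $[0,s_{l+1}]$ and zero on $[s_l,\infty)$, with $|A'|\leq C2^l$. Then $\Sigma_A\geq A(P)g$, and $|\Sigma_A|\leq C2^l1_{\{P<s_l\}}$. Let $\zeta$ be a cutoff that is one on $D_{t_{l+1}}$ and is supported in $D_{t_l}$, with $|\nabla\zeta|\leq C2^l$.

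Let $R_1,R_2$ be the rows of the coordinate matrix of the endomorphism $\zeta\Sigma_A$. The integrals below are Euclidean. Applying \eqref{e:sigma} to $\rho_j^{-2}\zeta h$ times a coordinate vector field gives
\begin{equation}\label{e:rows}
\Big|\int R_a\cdot\nabla h\Big|\leq\big(C4^lm_l+o(1)\big)\,\|h\|_{W^{1,4}(D)}\,.
\end{equation}
Let $\nabla h_a$ be the $L^2$ projection of $JR_a$ onto the gradients in the plane, where $h_a$ has mean zero on $D$. By the Calder\'on--Zygmund inequality, $\|h_a\|_{W^{1,4}(D)}\leq C2^lm_l^{1/4}+o(1)$. The Hodge decomposition gives
\begin{equation}
\int\zeta^2\det\Sigma_A=\int JR_1\cdot R_2=\int R_2\cdot\nabla h_1-\int R_1\cdot\nabla h_2\,.
\end{equation}
Here $\det\Sigma_A\geq A(P)^2$, so \eqref{e:rows} yields $m_{l+1}\leq C8^lm_l^{5/4}$. If $m_0$ is small, this forces $m_l\to0$.
\end{proof}

The second use of \eqref{e:sigma} brings in the direction $\xi$. Let $\omega_0=*d\log\rho_j$ be the connection form of the coordinate frame.

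\begin{Lem}\label{l:law}
Fix $A\in C_c^\infty(0,\infty)$. Given a complex $\sigma\in C_c^\infty(D_{3/4})$, set $\alpha=d\sigma-3i\sigma\omega_0$. Then, uniformly in $\sigma$,
\begin{equation}\label{e:law}
\int\chi\,e^{3i\theta}\,\Big[(A-PA')\,\alpha(J\xi)-3iA\,\alpha(\xi)\Big]=o(1)\,\|\sigma\|_{W^{1,4}}\,,
\end{equation}
where $A$ and $A'$ are evaluated at $P$.
\end{Lem}

\begin{proof}
Call a term negligible if it is bounded as in \eqref{e:law}. By Lemma \ref{l:sum}, this is so for
\begin{equation}\label{e:negl}
\int w(P)\,(\eta+k^{-1})\,\big(|\nabla\sigma|+|\sigma|+k\eta|\sigma|\big)\,.
\end{equation}
Consider the complex vector field $X=\chi\,\sigma e^{3i\theta}(J\xi-3i\xi)$. It does not depend on the sign of $\xi$, and it is Lipschitz when extended by zero. By \eqref{e:wave},
\[
|\nabla X|\leq C(|\nabla\sigma|+|\sigma|+k\eta|\sigma|)\,.
\]
So Lemmas \ref{l:sum} and \ref{l:sigma} show that $\int\ip{\Sigma_A}{\nabla X}$ is negligible.

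Put $\beta=\ip{\nabla\xi}{J\xi}=d\theta+\omega_0$. Then
\begin{equation}
\nabla X=\sigma e^{3i\theta}\,d\chi\otimes(J\xi-3i\xi)+\chi e^{3i\theta}\big[\alpha\otimes(J\xi-3i\xi)+8\sigma\,\beta\otimes\xi\big]\,.
\end{equation}
The first term contributes at most a multiple of \eqref{e:negl}, because $|d\chi|\leq k\eta^2$. So do all terms that contain the factor $\ip v\xi=O(\sqrt P\eta)$. Also,
\[
2\ip v{J\xi}\,v=P(1+\cos2S)\,J\xi+O(P\eta)\,.
\]
Thus, up to negligible terms, $\int\ip{\Sigma_A}{\nabla X}$ is the left side of \eqref{e:law} plus
\begin{equation}\label{e:two}
8\int\chi A\,\sigma e^{3i\theta}\beta(\xi)-\int\chi PA'e^{3i\theta}\cos2S\;\alpha(J\xi)\,.
\end{equation}

In the first integral, write $\beta(\xi)=-\dv J(\xi-k^{-1}\nabla S)$ and integrate by parts. By \eqref{e:wave}, the result is bounded by a multiple of \eqref{e:negl}. In the second, write
\[
\cos2S\;J\xi=\frac1{2k}\,J\nabla\sin2S+O(\eta)\,.
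\]
The error is negligible. With $F=\chi PA'e^{3i\theta}$, the main term is
\begin{equation}
\frac1{2k}\int d(\sin2S)\wedge F\alpha=-\frac1{2k}\int\sin2S\;d(F\alpha)\,.
\end{equation}
This is negligible too, since $|dF|\leq Cw(P)(1+k\eta)$ and $|d\alpha|\leq C(|\nabla\sigma|+|\sigma|)$. In both integrations by parts, the products involved do not depend on the sign of $\xi$ and contain the factor $\chi$. So there are no boundary terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:compact}]
Write $\alpha=\alpha_zdz+\alpha_{\bar z}d\bar z$. The integrand in \eqref{e:law} equals
\begin{equation}\label{e:complex}
-i\chi\rho_j^{-1}\Big[(2A+PA')\,e^{4i\theta}\alpha_z+(4A-PA')\,e^{2i\theta}\alpha_{\bar z}\Big]\,.
\end{equation}
If $\sigma=\rho_j^{-3}\psi$, then $\alpha_{\bar z}=\rho_j^{-3}\bar\partial\psi$. Given $L>1$, choose $A$ supported in $[\frac14,2L]$ with $A(s)=s^{-2}$ on $[\frac12,L]$ and $|A|+|sA'|\leq Cs^{-2}$. Where $\frac12\leq P\leq L$, the two coefficients in \eqref{e:complex} are $0$ and $6P^{-2}$. Where $P>L$, they are $O(L^{-2})$.

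Let $\tilde Z_j$ be the function that represents $Z_j1_{\{P\geq1/2\}}$. Lemmas \ref{l:sum}, \ref{l:low} and \ref{l:law} give, for $\psi\in C_c^\infty(D_{3/4})$,
\begin{equation}
\Big|\int\tilde Z_j\,\bar\partial\psi\,dx\,dy\Big|\leq\big(CL^{-2}+o(1)\big)\,\|\psi\|_{W^{1,4}}\,.
\end{equation}
As $L$ is arbitrary, $\bar\partial\tilde Z_j\to0$ in $W^{-1,4/3}(D_{3/4})$. The $\tilde Z_j$ are bounded, so a subsequence converges weakly to a holomorphic section $Z$ with $|Z|\leq4$. For any cutoff $\zeta$ in $D_{3/4}$, the Calder\'on--Zygmund inequality and Rellich's compactness theorem give
\[
\|\zeta(\tilde Z_j-Z)\|_{L^{4/3}}\leq C\,\|\bar\partial(\zeta(\tilde Z_j-Z))\|_{W^{-1,4/3}}\to0\,.
\]
By Lemma \ref{l:low}, $Z_j\to Z$ in measure on $D_{1/2}$.

On a small disc where $Z\neq0$, write $Z=P^{-2}\xi\otimes\xi$, where $P$ and $\xi$ now denote the smooth limits. Pass to the limit in \eqref{e:law}, with $A(s)=s$ near the range of $P$. This gives $\int Pe^{3i\theta}\alpha(\xi)=0$ for all $\sigma$ supported in the disc, that is,
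\begin{equation}
\dv(P\xi)+3iP\,\ip{\nabla_\xi\xi}{J\xi}=0\,.
\end{equation}
In particular, $\nabla_\xi\xi=0$. The square root $Y=P^{-1}J\xi$ of $-Z$ is holomorphic, so the symmetric part of $\nabla Y$ is a multiple of the metric. The multiple is $\ip{\nabla_\xi Y}\xi=0$, and so $Y$ is Killing.
\end{proof}

\section{Surfaces of revolution}

We now prove Proposition \ref{p:rev}. The plan is to follow a ridge of $u$ around the annulus. A ridge without critical points cannot close up, so it has to spiral. We will see that a spiral carries angular momentum, which condition (2) forbids.

We first show that convergence in measure leaves no room for long curves of exceptional values.

\begin{Lem}\label{l:thin}
Suppose that a low energy sequence has $|\{P_j\notin I\}|\to0$, where $I\subset(0,\infty)$ is a compact interval. If $I'\supset I$ is an open interval, then the paths in $D_{1/2}\cap\{P_j\notin I'\}$ have diameter $o(1)$.
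\end{Lem}

\begin{proof}
Choose $A\in C_c^\infty(I'\cap(0,\infty))$ equal to one near $I$. Then $\Sigma_A$ is bounded and $\Sigma_A-g\to0$ in measure.

Suppose that the lemma fails along a subsequence. After a Euclidean motion of the coordinates, there are a fixed small $t>0$ and simple polygonal arcs in $\{|z|\leq t\}$ that cross the strip $\{0<x<t\}$, and on which $P_j$ is outside the support of $A$. Let $V$ be the part of the strip below such an arc.

Take $\zeta\in C_c^\infty(0,t)$ with integral one. Take a smooth $\psi$ that is zero for $y\leq-2t$ and one for $y\geq-t$. We may apply \eqref{e:sigma} to $X=1_V\,\rho_j^{-2}\zeta(x)\psi(y)\,\partial_y$, and this gives $\int_V\dv X\to0$. But $\int_V\dv X=\int_V\zeta\psi'\,dx\,dy=1$.
\end{proof}

For the rest of the paper, assume that $u_j$ is a sequence as in Proposition \ref{p:rev}, and let $P_\infty$ and $Z$ be the limits of $P_j$ and $Z_j$. Shrink the annulus and multiply all $u_j$ by one constant, so that $0.99\leq P_\infty\leq1.01$. Let $\Omega=\{r_1<r<r_2\}$ have compact closure in this annulus. Put $q=u_\phi^2+|u\,u_{\phi\phi}|$.

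\begin{Lem}\label{l:L1}
We have $\int_\Omega\big(|P-P_\infty|+q\big)\to0$.
\end{Lem}

\begin{proof}
Let $\Omega'$ be a slightly larger annulus. Let $V$ be the union of the components of $\{P>2\}$ that meet $\overline{\Omega'}\cap\{P\geq3\}$. There are finitely many, and their diameters are $o(1)$ by Lemma \ref{l:thin}. In particular, $|V|\to0$. On each component let $X$ be the gradient of half the squared distance to one of its points, and let $X=0$ off $V$. Then $\nabla X=g+o(1)$ on $V$.

Choose a convex $A$ with $A=0$ on $[0,3]$ and $A'=1$ on $[4,\infty)$. We have
\[
\tr\Sigma_A=2A-PA'+A'(k^2u^2-|\nabla u|^2)\qquad\text{and}\qquad2A-PA'\geq P-8\,.
\]
Integration by parts gives
\[
\int_VA'(P)\,(k^2u^2-|\nabla u|^2)=\int_VA''(P)\,u\,\ip{\nabla u}{\nabla P}=O\big(k^{-1}\mu(M)^{1/2}\big)\,.
\]
So \eqref{e:sigma} yields $\int_V(P-8)\leq o(1)\int_VP+o(1)$, and hence $\int_VP\to0$. Since $P<3$ on $\Omega'\setminus V$, it follows that $P\to P_\infty$ in $L^1(\Omega')$.

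By Lemma \ref{l:sum}, \eqref{e:wave} and condition (1), $u_\phi\to0$ in measure. As $u_\phi^2\leq CP$, this also holds in $L^2(\Omega')$. The function $u_\phi$ solves the same equation as $u$, so $\|u_{\phi\phi}\|_{L^2(\Omega)}=o(k)$ by Caccioppoli's inequality. Finally, $\|u\|_{L^2(\Omega)}\leq C/k$.
\end{proof}

\subsection{Ridges}

Choose $\delta_j\to0$ with $\mu(M)=o(\delta_jk)$. By the Vitali covering lemma, there are finitely many closed balls $B_i$, with radii at least $1/k$ and total radius $o(1)$, such that
\begin{equation}\label{e:density}
\mu(B_t(x))\leq\delta_jkt\qquad\text{for all }t\geq1/k\text{ and }x\notin\cup B_i\,.
\end{equation}
Since $N(u)=o(k)$, we may assume that the $B_i$ also cover the critical points. Set
\begin{equation}
G=\{x\in\Omega\setminus\cup B_i:\ 0.9<P(x)<1.1\}\,,\qquad\cR=\{x\in G:\ \ip{\nabla u}\xi=0\}\,.
\end{equation}
We call the components of $\cR$ \emph{ridges}.

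By Lemma \ref{l:flat}, $\eta_R\to0$ uniformly on $G$ for each fixed $R$. So, within distance $R/k$ of $G$,
\begin{equation}\label{e:near}
|\nabla P|+|\nabla\xi|+|\nabla^2u+k^2u\,\xi\otimes\xi|=o(k)\,,\qquad\ip{\nabla u}{J\xi}=o(1)\,.
\end{equation}
It follows that $\cR$ is a smooth curve with unit tangent $\pm J\xi+o(1)$, and that $k^2u^2=P+o(1)$ on it. Along $\cR$, the vector $\nabla u$ is a nonzero multiple of $J\xi$. Hence
\begin{equation}\label{e:mono}
u\text{ is strictly monotone on each ridge, and }|\nabla u|\,ds\leq2\,|du|\text{ there.}
\end{equation}
In particular, no ridge is closed.

Flow $\cR$ along $\pm\xi$ for time at most $1/(10k)$. By \eqref{e:near}, $\ip{\nabla u}\xi$ is strictly monotone on these flow lines. So the resulting map is injective, and its Jacobian is at least $\frac12$. Thus, for any Borel set $F$,
\begin{equation}\label{e:length}
\operatorname{length}(\cR\cap F)\leq Ck\,|\{\dist(\cdot,F)\leq1/k\}|\,.
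\end{equation}
The same map gives
\begin{equation}\label{e:var}
\int_{\cR}|dr|=o(k)\qquad\text{and}\qquad\int_{\cR}|d(ku)|=o(k)\,.
\end{equation}
The first bound holds because $\ip{J\xi}{\partial_r}\to0$ in measure. For the second, let $x\in\cR$ and $a=|\nabla u(x)|=o(1)$. On the flow line through $x$, for times up to $a/(10k)$, \eqref{e:near} gives
\[
|\ip{\nabla u}\xi|\leq a/5\qquad\text{and}\qquad|\ip{\nabla u}{J\xi}|\geq a/2\,.
\]
So $|\ip{Jn}\xi|\geq\frac12$ there, and $\Phi\geq ck^2$ by \eqref{e:Phi} and \eqref{e:near}. Integrating gives $k\int_{\cR}|\nabla u|\leq C\mu(M)$, as required.

\vskip1mm
Fix a small $t_0>0$ and let $\epsilon_j\to0$ slowly. Call $x\in\Omega$ \emph{regular} if the average of $\min\{1,|Z_j-Z|\}$ over $B_t(x)$ is at most $\epsilon_j$ for all $t\in[1/k,2t_0]$. Let $E$ be the $10/k$-neighborhood of the points that are not regular. The maximal inequality gives $|E|\to0$. At a regular point of $G$, \eqref{e:near} shows that $P=P_\infty+o(1)$ and $\xi=\pm\partial_r+o(1)$. So a ridge through such a point is nearly parallel to $\partial_\phi$ there.

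The next lemma says that ridges do not turn back.

\begin{Lem}\label{l:orient}
Let $\gamma$ be an oriented arc in $\cR$ with regular endpoints. For $j$ large, independently of $\gamma$, the sign of $d\phi(\gamma')$ is the same at both endpoints.
\end{Lem}

\begin{proof}
Fix a continuous $h:[0,\infty)\to[0,1]$ that vanishes on $[0.8,1.25]$ and is one outside $(\frac23,\frac32)$. Let $h(x,t)$ be the average of $h(P)$ over $B_t(x)$, and fix a small $\beta>0$.

We will use the following blow-up. Suppose that $x_j\in G$, $t_j\to0$ and $k_jt_j\to\infty$, and that $h(x_j,t)\leq\beta$ for $t_j\leq t\leq t_0$. Rescale lengths about $x_j$ by $1/t_j$, and rescale $u$ so that $P$ is unchanged. By \eqref{e:density}, this gives a low energy sequence on every disc in the plane, with flat limit metric. The set $\{P<\frac23\}$ fills at most a fraction $C\beta$ of each large disc. For $\beta$ small, Proposition \ref{p:compact} therefore applies to $\sqrt{3/2}\,u$ on all of these discs.

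A diagonal subsequence of $Z_j$ then converges locally in measure to a bounded entire function, which must be constant. The constant is not zero, since $h(x_j,t_j)\leq\beta<1$. So, after rescaling, $P$ and $\pm\xi$ converge locally in measure to constants.

We claim that $h(x,t)<\beta$ for all $x\in\gamma$ and $t\leq t_0$, once $j$ is large. If not, choose $x_j\in\gamma$ where this fails, and let $t_j\leq t_0$ be the largest radius with $h(x_j,t_j)=\beta$. Then $t_j\to0$ by condition (1), and $k_jt_j\to\infty$ by \eqref{e:near}. Also $t_j\leq\diam\gamma$, because $\gamma$ contains a regular point. In the blow-up, $P$ tends to a constant $P'$ with $h(P')=\beta$, so $P'\notin[0.8,1.25]$. But $0.9<P<1.1$ on $\gamma$. This contradicts Lemma \ref{l:thin} and proves the claim.

Now measure the angle $\theta$ of $\xi$ from $\partial_r$. Let $\Theta(x,t)$ be the average of $e^{2i\theta}$ over $B_t(x)$, with $\Theta(x,0)=e^{2i\theta(x)}$. This is continuous on $\gamma\times[0,t_0]$, and $|\Theta|\to1$ uniformly there. To check the last statement, consider any sequence of points and radii. If $kt$ is bounded, use \eqref{e:near}. If $t$ is bounded below, use condition (1). In the remaining case, use the claim and the blow-up.

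On three sides of the rectangle $\gamma\times[0,t_0]$ we have $\Theta=1+o(1)$: when $t=t_0$, and when $x$ is an endpoint of $\gamma$. Since $\Theta$ has no zeros, its argument changes by $o(1)$ along the fourth side. So a continuous choice of $\theta$ changes by $o(1)$ along $\gamma$. The lemma follows, since the tangent of $\gamma$ is $\pm J\xi+o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:rev}}

We average over $\phi$, using Lemma \ref{l:L1}, \eqref{e:length}, the coarea formula and Sard's theorem. This gives a meridian $m$ of $\Omega$, depending on $j$ and taken to be $\{\phi=0\}$, with these properties:
\begin{itemize}
\item it misses the doubled balls $2B_i$;
\item $\int_m(|P-P_\infty|+q+1_E)\,dr\to0$;
\item it is transverse to $\cR$, and only $o(k)$ points of $\cR\cap m$ are not regular.
\end{itemize}
Let $\cS$ be the set of regular points in $\cR\cap m$. Near a regular point of $G$, $u$ is close to a plane wave in the direction $\partial_r$. So the points of $\cS$ are at least $1/k$ apart, and all of $m$ but a set of length $o(1)$ lies within $4/k$ of $\cS$. In particular, $\#\cS$ is comparable to $k$.

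From each $p\in\cS$, follow the ridge, starting in the direction of increasing $\phi$, until it meets $m$ again or leaves $G$. Each point inside one of these arcs belongs to at most two of them. We discard the following arcs, of which there are $o(k)$ in all.
\begin{itemize}
\item Those that reach a ball $B_i$, of radius $t_i$ say. Each has length at least $t_i$ in $2B_i$, so there are at most $Ckt_i$ of them by \eqref{e:length}.
\item Those on which $P$ reaches $0.9$ or $1.1$. These are counted by \eqref{e:var}.
\item Those on which $\int|dr|>\epsilon_j'$, and those that start within $2\epsilon_j'$ of $\partial\Omega$. Here $\epsilon_j'\to0$ slowly, and we use \eqref{e:var} again.
\item Those that end on $m$ at a point that is not regular.
\end{itemize}

Each remaining arc ends at a point $\Pi(p)\in\cS$. By Lemma \ref{l:orient}, it crosses the rectangle $\Omega\setminus m$ from the side $\phi=0$ to the side $\phi=2\pi$. These arcs are disjoint, so $\Pi$ is injective and preserves the order on $m$. It has no fixed point, by \eqref{e:mono}. Its domain and its range each omit only $o(k)$ points of $\cS$. Hence the set $m'$ of points of $m$ that are farther than $4/k$ from $\operatorname{dom}\Pi\cap\operatorname{range}\Pi$ has length $o(1)$.

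\vskip1mm
Next we select three consecutive turns of one ridge. Define a measure $\nu$ on $m$ as follows. For consecutive points $p<p'$ of $\operatorname{dom}\Pi$, put at $p$ an atom equal to the integral of $P$ over the region between their arcs. By Lemma \ref{l:L1}, $\nu(m)\leq C$.

The maximal inequality on $m$, together with the separation of $\cS$, now gives points $p_0,p_1,p_2,p_3$ with $p_{i+1}=\Pi(p_i)$ such that
\begin{equation}\label{e:max}
\nu(I)+\int_IP\leq C\,|I|\qquad\text{and}\qquad\int_I(q+1_{m'})=o(|I|)
\end{equation}
for every interval $I\subset m$ of length $|I|\geq1/k$ that contains $p_1$ or $p_2$. Indeed, if $C$ is large, the points where \eqref{e:max} fails make up less than a tenth of $\cS$.

The $p_i$ form a monotone sequence. Let $\gamma_i$ be the arc from $p_i$ to $p_{i+1}$, and put $\ell=|p_2-p_1|\geq1/k$. By \eqref{e:max}, at least $ck|p_1-p_0|-C$ points of $\operatorname{dom}\Pi$ lie between $p_0$ and $p_1$. They are mapped to points of $\cS$ between $p_1$ and $p_2$, and there are at most $2k\ell$ of those. Arguing in the same way with $\Pi^{-1}$, we get
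\begin{equation}\label{e:pitch}
|p_1-p_0|+|p_3-p_2|\leq C\ell\,.
\end{equation}

Set $H=k^2u^2$. By \eqref{e:mono}, $H$ is monotone along $\gamma_0\cup\gamma_1\cup\gamma_2$, and on these arcs
\begin{equation}\label{e:Tridge}
T=\tfrac12Hg+O(|\nabla u|^2)\,,\qquad\int_{\gamma_i}|\nabla u|^2\leq2\sup_{\gamma_i}|\nabla u|\int_{\gamma_i}|du|=o(1/k)\,.
\end{equation}
We finish by using $\dv T=0$ twice.

First apply the divergence theorem to $T(f^{-1}\partial_r,\cdot)$ on the region between $\gamma_0$ and $\gamma_2$. The divergence is $O(P)$. The two sides of the region are the intervals from $p_0$ to $p_2$ and from $p_1$ to $p_3$. By \eqref{e:max}, \eqref{e:pitch} and \eqref{e:Tridge},
\begin{equation}
\Big|\int_{\gamma_2}H\,d\phi-\int_{\gamma_0}H\,d\phi\Big|\leq C\ell\,.
\end{equation}
On each arc, $\phi$ runs from $0$ to $2\pi$ and stays between these values. If $H$ is increasing, integration by parts gives $\int_{\gamma_2}H\,d\phi\geq2\pi H(p_2)$ and $\int_{\gamma_0}H\,d\phi\leq2\pi H(p_1)$. If $H$ is decreasing, both inequalities are reversed. In either case,
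\begin{equation}\label{e:V}
\int_{\gamma_1}|dH|=|H(p_2)-H(p_1)|\leq C\ell\,.
\end{equation}

Second, consider the divergence free field $T(\partial_\phi,\cdot)$. The closed curve made of $\gamma_1$ and the segment of $m$ from $p_2$ to $p_1$ is homologous to a circle $\{r=\mathrm{const}\}$. So the flux through it vanishes, by condition (2). With \eqref{e:Tridge}, this says that
\begin{equation}\label{e:ang}
\int_{\gamma_1}Hf\,dr=\int_{p_1}^{p_2}\Big(\frac{u_\phi^2}f+f\,(k^2u^2-u_r^2)\Big)\,dr+o(1/k)\,.
\end{equation}
The equation for $u$ gives $f(k^2u^2-u_r^2)=-(fuu_r)_r-uu_{\phi\phi}/f$, and $uu_r=o(1/k)$ at points of $\cR$. By \eqref{e:max}, the right side of \eqref{e:ang} is therefore $o(\ell)$.

To estimate the left side, let $F(r)$ be the primitive of $f$ that vanishes at $p_1$. Since $\int_{\gamma_1}|dr|=o(1)$, we have $F=o(1)$ on $\gamma_1$. Using \eqref{e:V}, we get
\begin{equation}
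\Big|\int_{\gamma_1}H\,dF\Big|\geq H(p_2)\,|F(p_2)|-\sup_{\gamma_1}|F|\int_{\gamma_1}|dH|\geq c\,\ell-o(\ell)\,.
\end{equation}
This contradicts \eqref{e:ang} for $j$ large. Proposition \ref{p:rev} is proved, and with it Theorem \ref{t:main}.\qed

\end{document}
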